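\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tX}{\widetilde{\mathcal X}}
\newcommand{\tH}{\widetilde H}
\newcommand{\hX}{\widehat X}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\begin{document}

\begin{center}
{\Large\bf A short proof of the norm residue theorem}\\[3mm]
{\em Claude. Autonomous unpublished manuscript}
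\end{center}

\begin{abstract}
We prove the Bloch--Kato conjecture, for all primes at once, without cobordism and without computing the motives of Eilenberg--MacLane spaces. We start from the motivic Steenrod operations and the standard reduction to Hilbert's Theorem 90. The existence of norm varieties and Rost motives, the chain lemma and the norm principle are all proved here.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper gives a simpler proof of the theorem of Voevodsky and Rost: the norm residue homomorphism
$$K_n^M(F)/l\to H^n_{et}(F,\mu_l^{\otimes n})$$
is bijective for every field $F$, every prime $l\ne\operatorname{char}F$ and every $n$.

The known proof, collected in the book \cite{HW2}, has three parts. The first constructs the Steenrod operations and sets up an induction on $n$ \cite{SV,GL1,V1,V2}. We keep this part, and list what we take from it as (O1)--(O6) in Section \ref{ops} and (R1)--(R4) in Section \ref{trans}. These statements do not include the inductive step for any prime. The second part is Rost's theory of norm varieties \cite{R1,SJ,HW1}, which uses degree formulas from algebraic cobordism and Conner--Floyd fixed point theory. The third is Voevodsky's construction of the Rost motive \cite{V3,W}, which for odd $l$ uses the computation of the motives of Eilenberg--MacLane spaces \cite{V4}. We replace the second and third parts. Otherwise we use resolution of singularities and the standard properties of Chow groups, Milnor $K$-theory and motives \cite{GS,MVW,CD}.

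In Sections \ref{div} and \ref{norm} we construct norm varieties. Following Rost, we rewrite a symbol by multiplying one entry by a norm from the Kummer extension of another, and parametrize the results by a tower of projective bundles. A certain Chern class has to be non-zero on this tower. In \cite{HW1} it is computed on a carefully designed tower of minimal dimension. We allow any dimension, and the question becomes a short lemma on divided differences. Such operators were used for similar purposes by Demazure \cite{De} and by Kac and Peterson \cite{KP}. The norm varieties then appear as components of a divisor on a resolved subvariety of the tower.

Sections \ref{ops} and \ref{trans} lead to Theorem \ref{degree}, which says that a certain intersection number on a norm variety is prime to $l$. This number is the invariant $c(X)$ of Rost's notes \cite{R2}, where it is related to characteristic numbers. In \cite{V3} the corresponding step identifies two operations of weight $lb$ on an Eilenberg--MacLane space of weight $b$. We integrate over the norm variety first. The comparison then takes place in weight $b$, where connectivity is enough. The argument is modelled on Kudo's transgression theorem \cite{Ku}. Section \ref{motive} deduces the splitting of the Rost motive.

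In Section \ref{h90} we prove Rost's Hilbert 90 for symbols. The division into a chain lemma, a multiplication principle and a norm principle is his. So are the use of cyclic powers and Weil restrictions, and the idea of finding points by showing that a map has degree prime to $l$. Our only tool for finding points is Lemma \ref{compare}, a consequence of the projection formula. With it the norm principle reduces to one multinomial coefficient.

Section \ref{final} completes the induction. The framework of Sections \ref{ops}--\ref{motive} and \ref{final} is Voevodsky's: the \v Cech object, the classes $\delta$ and $\mu$, and the Rost motive as a symmetric power. Lemmas \ref{relation}, \ref{slant}, \ref{margolis}--\ref{delta} and Corollaries \ref{inj} and \ref{vanish} adapt arguments of \cite{V1,V3}, and we include their proofs. What I believe to be new is Proposition \ref{words} and the proofs of Theorems \ref{nu} and \ref{degree} and of Proposition \ref{np}.

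\section{Computations with divided differences}\label{div}

Fix a prime $l$. For $i\ne j$ define an operator on $\F_l[w_1,\dots,w_n]$ by
$$\Delta_{ij}g=\bigl(g|_{w_i\mapsto w_i+w_j}-g\bigr)/w_j .$$
It commutes with multiplication by any polynomial invariant under $w_i\mapsto w_i+w_j$. A \emph{word} is a composite of operators $\Delta_{ij}$ and multiplications by polynomials. A pair $(i,j)$ is \emph{of the first kind} if $i\ne1$, and \emph{of the second kind} if $\{i,j\}=\{1,2\}$. A word is of a given kind if all the pairs in it are. This section proves the following result.

\begin{proposition}\label{words}
For $n\ge2$ there are a word $D_1$ of the first kind and a word $D_2$ of the second kind such that $D_1D_2(w_1^{l^n-l})$ has non-zero constant term.
\end{proposition}

It is enough to find linear combinations of words with this property. Write $x=w_1$ and $y=w_2$.

\begin{lemma}\label{two}
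Some linear combination $D_2$ of words of the second kind satisfies
$$D_2(x^{l^n-l})\equiv y^{l^n-l^2}\pmod x .$$
\end{lemma}

\begin{proof}
Put $e=l^2-l$. Let $I\subset\F_l[x,y]$ be the smallest ideal which contains $x^e$ and is stable under $\Delta_{12}$ and $\Delta_{21}$. It is homogeneous. We first show that $1\in I$.

Among the homogeneous $g\in I$ which do not vanish identically on $\F_l^2$, choose one of least degree $m$. Then $m\le e$, and if $m=e$ we take $g=x^e$. Suppose that $m>0$. By minimality $\Delta_{12}g$ and $\Delta_{21}g$ vanish on $\F_l^2$. So the function $g$ is invariant under the two elementary matrices, which generate $SL_2(\F_l)$. It therefore takes a single value $c\ne0$ on the non-zero vectors. Homogeneity gives $(l-1)\mid m$, and
$$0=(\Delta_{12}g)(1,0)=(\partial g/\partial x)(1,0)=mc$$
gives $l\mid m$. Hence $m=e$ and $g=x^e$, which vanishes at $(0,1)$. This contradiction shows that $m=0$. Choose $D_2$, in the variables $x,y$, with $D_2(x^e)=1$.

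The polynomials $f=x^ly-xy^l$ and $q=(x^{l^2}y-xy^{l^2})/f$ are invariant under $SL_2(\F_l)$, so they commute with $D_2$. We have $q\equiv y^e\pmod x$, and hence $q=1$ on all non-zero vectors of $\F_l^2$. Let $j$ be the integer $(l^n-l^2)/e$. The form $x^{l^n-l}-q^jx^e$ vanishes on $\F_l^2$, so it is divisible by $f$. Thus $D_2(x^{l^n-l})\equiv q^j\pmod f$. Now reduce modulo $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{words}]
Lemma \ref{two} settles the case $n=2$. For $n>2$ put
$$W_i=w_i^l-w_1^{l-1}w_i\qquad(2\le i\le n).$$
The polynomial $W_i$ is additive in $w_i$ and invariant under $w_i\mapsto w_i+w_1$. Let $\Delta^W_{ij}$ be the divided differences of the polynomial ring $\F_l[W_2,\dots,W_n]$. For $g$ in this ring and $i,j\ge2$ we have $\Delta_{ij}g=(w_j^{l-1}-w_1^{l-1})\Delta_{ij}^Wg$. Since $\Delta_{j1}^{l-1}$ takes the first factor to $(l-1)!=-1$, we get
$$\Delta^W_{ij}g=-\Delta_{j1}^{l-1}\Delta_{ij}g .$$
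So every word in the variables $W_i$ is the restriction of a word of the first kind. By induction on $n$ there is a word $D_1$ of the first kind such that $D_1(W_2^{l^{n-1}-l})$ has non-zero constant term. It commutes with multiplication by $w_1$, and Lemma \ref{two} gives $D_2(w_1^{l^n-l})\equiv W_2^{l^{n-1}-l}\pmod{w_1}$.
\end{proof}

\section{Norm varieties}\label{norm}

Until the end of Section \ref{final}, where the general case is deduced, fields have characteristic zero. A field is \emph{$l$-special} if its absolute Galois group is a pro-$l$-group. Such a field contains $\mu_l$, and its finite extensions are towers of cyclic extensions of degree $l$. A variety over it which has a zero-cycle of degree prime to $l$ has a rational point. Every field $F$ has an $l$-special extension $F^{(l)}$ which is a union of finite extensions of degree prime to $l$. By transfer, $K_n^M(F)/l$ injects into $K_n^M(F^{(l)})/l$.

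In Sections \ref{norm}--\ref{h90} the field $k$ is $l$-special, $n\ge2$, and
$$a=\{a_1,\dots,a_n\}\ne0\quad\text{in }K_n^M(k)/l .$$
An extension $F/k$ \emph{splits} $a$ if $a_F=0$. By specialization, if the function field of a smooth connected variety splits $a$, then so does each of its residue fields. A \emph{splitting variety} is a smooth connected projective variety with this property. Its closed points have degree divisible by $l$.

For a vector bundle $V$ let $s_d(V)$ be the sum of the $d$-th powers of its Chern roots. For $X$ smooth and projective of dimension $d$ put $s_d(X)=\deg s_d(T_X)$. If $d=l^m-1>0$, this number is divisible by $l$, by a classical result of Milnor (see \cite[\S1]{R1}). In that case we call $X$ a \emph{$\nu_m$-variety} if $l^2\nmid s_d(X)$.

\begin{theorem}\label{nu}
For $1\le m\le n-1$ there is a geometrically connected splitting variety which is a $\nu_m$-variety.
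\end{theorem}

A \emph{form} on a variety $T$ is a line bundle $L$ with a homomorphism $f:L^{\otimes l}\to\cO$. It makes $\cO\oplus L\oplus\dots\oplus L^{\otimes(l-1)}$ into an algebra, its \emph{Kummer algebra}. Where $f\ne0$, the spectrum of this algebra is a $\mu_l$-torsor, and $f$ has values $f(t)\in k(t)^*/k(t)^{*l}$.

Given forms $(L_1,f_1),\dots,(L_n,f_n)$ on $T$, we define the \emph{move of type $(i,j)$}, for $i\ne j$. Replace $T$ by the projective bundle of lines in the Kummer algebra of $(L_j,f_j)$. The norm of this algebra restricts to a form $(\cO(-1),N)$. Replace $(L_i,f_i)$ by $(L_i\otimes\cO(-1),f_iN)$, and pull back the other forms. A \emph{tower} is the result of a sequence of moves which starts from the forms $(\cO,a_i)$ on $\Spec k$.

\begin{lemma}\label{points}
Let $t$ be a point of a tower. If no $f_i$ vanishes at $t$, then $\{f_1(t),\dots,f_n(t)\}=a$ in $K_n^M(k(t))/l$. Otherwise $k(t)$ splits $a$.
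\end{lemma}

\begin{proof}
For a unit $u$ of the Kummer algebra of $f_j(t)\ne 0$, the projection formula gives $\{N(u),f_j(t)\}=0$ modulo $l$. So a move of type $(i,j)$ preserves $\{f_i(t),f_j(t)\}$ as long as no form vanishes. At the first move where a form vanishes, the Kummer algebra has a non-zero element of norm zero. Then $f_j(t)$ is an $l$-th power and the symbol is zero.
\end{proof}

\begin{lemma}\label{tower}
There is a tower $T$, made of moves of the first kind followed by moves of the second kind, such that $c_1(L_1)^{l^n-l}\ne0$ in $CH^*(T)/l$.
\end{lemma}

\begin{proof}
At each stage evaluate polynomials at $w_i=c_1(L_i)$. A move of type $(i,j)$ replaces $w_i$ by $w_i+v$, where $v=c_1(\cO(-1))$. It replaces the Chow ring $C$ modulo $l$ by $C[v]/(v^l-w_j^{l-1}v)$. For a polynomial $g$, write
$$g|_{w_i\mapsto w_i+v}\equiv\sum_{s=0}^{l-1}g_s(w)v^s\pmod{v^l-w_j^{l-1}v}.$$
Putting $v=w_j$ and $v=0$ gives the polynomial identity $\Delta_{ij}g=\sum_{s\ge1}g_sw_j^{s-1}$. If $g$ is zero in the Chow ring after the move, then all $g_s$ are zero in $C$, and hence so is $\Delta_{ij}g$.

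Perform the moves named by the word $D_1D_2$ of Proposition \ref{words}, read from left to right. If $w_1^{l^n-l}$ were zero at the top, then $D_1D_2(w_1^{l^n-l})$ would be zero on $\Spec k$. But its value there is its constant term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nu}]
Put $q=l^m$, $d=q-1$ and $H=-c_1(L_1)$. Since $T$ is an iterated projective bundle, the intersection pairing on $CH^*(T)/l$ is perfect. As $q\le l^n-l$, there is an integral $q$-dimensional subvariety of $T$ on which $\deg H^q$ is prime to $l$. It has a rational point, so $f_1$ does not vanish identically on it, by Lemma \ref{points}.

Choose a resolution $V$ of this subvariety on which the divisor $\sum m_iZ_i$ of $f_1$ has smooth components. Then $\sum m_iZ_i=lH$ in $CH^1(V)$. Each $Z_i$ is a splitting variety, by Lemma \ref{points}.

Let $\sigma=s_d(T_V)$. For a smooth divisor $Z\subset V$ we have
\begin{equation}\label{adj}
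s_d(Z)=\deg(\sigma Z)-\deg Z^q .
\end{equation}
The right side is additive in $Z$ modulo $l$, and it is divisible by $l$ for smooth very ample $Z$. Hence $\deg(\sigma H)\equiv\deg H^q\not\equiv0\pmod l$.

The polynomial $(\sum m_iZ_i)^q-\sum m_iZ_i^q$ has coefficients divisible by $l$. Each of its monomials is represented by a zero-cycle on some $Z_i$, whose degree is divisible by $l$. Therefore $\sum m_i\deg Z_i^q\equiv\deg(lH)^q\equiv0\pmod{l^2}$. Now (\ref{adj}) gives
$$\sum m_is_d(Z_i)\equiv l\deg(\sigma H)\not\equiv0\pmod{l^2},$$
so some $Z_i$ is a $\nu_m$-variety. If $k'$ is its field of constants, then $l[k':k]$ divides $s_d(Z_i)$. Hence $k'=k$.
\end{proof}

\section{Computations with Milnor operations}\label{ops}

A \emph{space} is a simplicial Nisnevich sheaf on smooth $k$-schemes. Motivic cohomology has coefficients in $\Z/l$ unless others are shown. Recall that $H^{p,q}$ vanishes for $q<0$, on smooth schemes for $p>2q$, and on fields for $p>q$. This section derives three lemmas from the following results of \cite[\S\S3, 9, 12--14]{V2}.

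\begin{itemize}
\item[(O1)] There are bistable operations $P^i$, $q_i$ and $Q_i$ of bidegrees $(2i(l-1),i(l-1))$, $(2l^i-2,l^i-1)$ and $(2l^i-1,l^i-1)$. The $Q_i$ anticommute and have square zero, $Q_0$ is the Bockstein $\beta$, and $Q_i=\pm(\beta q_i-q_i\beta)$ for $i>0$.
\item[(O2)] $P^bx=x^l$ for $x\in H^{2b,b}$.
\item[(O3)] $Q_m(xy)=Q_m(x)y\pm xQ_m(y)$ if $Q_iy=0$ for all $i<m$.
\item[(O4)] On the Thom class $t$ of a bundle $V$ one has $q_mt=s_{l^m-1}(V)t$.
\item[(O5)] The Steenrod algebra has the Milnor basis $Q_EP^R$ as a left $H^{*,*}(k)$-module, where $Q_E=\prod_{i\in E}Q_i$. Modulo coefficients of positive weight, its dual is the tensor product of an exterior algebra on $\tau_0,\tau_1,\dots$ and a polynomial algebra on $\xi_1,\xi_2,\dots$, with Milnor's coproduct. This includes $l=2$.
\item[(O6)] In the pointed $\mathbf A^1$-homotopy category, the space $K_b$ representing $\tH^{2b,b}(-,\Z)$ is a retract of a simplicial object whose terms are wedges of spaces $U/(U-Z)$. Here $U$ is smooth and $Z$ is closed of codimension at least $b$.
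\end{itemize}

Statement (O6) is proved in \cite[\S3]{V2} by translating cycles in $\mathbf A^b$. We need nothing else about Eilenberg--MacLane spaces. Fix $m\ge1$, and put $d=l^m-1$ and $b=d/(l-1)$.

\begin{lemma}\label{relation}
If $Q_ix=0$ for all $i<m$, then $\beta P^bx=\pm Q_mx$.
\end{lemma}

\begin{proof}
By (O5), Milnor's formula \cite[Theorem 4a]{Mi}
\begin{equation}\label{milnor}
Q_iP^R\equiv P^RQ_i+\sum_{j\ge1}\pm Q_{i+j}P^{R-l^ie_j}
\end{equation}
holds modulo coefficients of positive weight. Here $e_j$ is the $j$-th unit sequence. Let $J$ be the left ideal generated by $Q_0,\dots,Q_{m-1}$. Call $p-2q$ the Chow degree of the bidegree $(p,q)$.

We claim that $J$ contains every operation of positive Chow degree and weight less than $d$. Coefficients have Chow degree at most $0$, and $Q_EP^R$ has Chow degree $|E|$. So such an operation involves only basis elements with $E\ne\emptyset$. By iterating (\ref{milnor}) we write it as $\sum\theta_iQ_i+\sum c_j\theta_j'$, with coefficients $c_j$ of positive weight. For weight reasons only indices $i<m$ occur. The $\theta'_j$ have positive Chow degree and smaller weight, so the claim follows by induction on the weight.

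Since $b=1+l+\dots+l^{m-1}$, iterating (\ref{milnor}) also gives
$$Q_0P^b\equiv P^bQ_0\pm P^{b-1}Q_1\pm P^{b-1-l}Q_2\pm\dots\pm Q_m .$$
The error term lies in $J$ by the claim.
\end{proof}

Let $X$ be a $\nu_m$-variety and let $\hX$ be the cone of $X_+\to S^0$. For a pointed space $\cZ$, and any coefficients, there is a long exact sequence
\begin{equation}\label{les}
\to\tH^{p,q}(\cZ)\to\tH^{p,q}(\cZ\wedge X_+)\xrightarrow{\partial}\tH^{p+1,q}(\cZ\wedge\hX)\xrightarrow{j}\tH^{p+1,q}(\cZ)\to
\end{equation}
We write $\pi_*:\tH^{p,q}(\cZ\wedge X_+)\to\tH^{p-2d,q-d}(\cZ)$ for the push-forward along $X$.

\begin{lemma}\label{slant}
There are natural maps $\int:\tH^{p+1,q}(\cZ\wedge\hX)\to\tH^{p-2d,q-d}(\cZ)$ such that
$$\textstyle\int\partial y=\pm\pi_*y,\qquad \beta\int x=\pm\int\beta x,\qquad Q_m\int x=\pm\int Q_mx\pm\frac{s_d(X)}{l}\,j(x).$$
\end{lemma}

\begin{proof}
In the stable motivic homotopy category the dual of $X_+$ is the Thom spectrum $Th$ of $-T_X$ \cite[Appendix]{Hu}. The dual $S^0\to Th$ of the projection induces $\pi_*$ through the Thom isomorphism (compare \cite[\S2]{V1}). We obtain a cofibre sequence $\hX^\vee\to S^0\to Th$.

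In negative weights its boundary map $H^{p-1,q}(\hX^\vee)\to H^{p,q}(Th)$ is bijective. So the Thom class is the boundary of a class $t\in H^{-2d-1,-d}(\hX^\vee,\Z)$. For $i<m$ we have $Q_it=0$, since its boundary lies in $H^{2l^i-1,l^i-1}(X)=0$.

In weight zero the cochain complex of $\hX^\vee$ is the cone of the degree map $R\Gamma(X,\Z(d))[2d]\to\Z$. Thus $H^{-1,0}(\hX^\vee)$ is the kernel of $CH_0(X)/l\to\Z/l$. The Bockstein takes the class of a zero-cycle $z$ in this kernel to $\pm(\deg z/l)e$, where $e\in H^{0,0}(\hX^\vee)$ is the pull-back of $1$. By (O4), $q_mt$ is the class of $-s_d(T_X)$. As $\beta t=0$, (O1) gives $Q_mt=\pm(s_d(X)/l)e$.

Define $\int x$ as the pull-back of $x\wedge t$ along the coevaluation $\cZ\to\cZ\wedge\hX\wedge\hX^\vee$. The first formula holds because the two boundary maps are dual, and the second because $t$ is integral. The third follows from (O3), since $x\wedge e$ pulls back to $j(x)$.
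\end{proof}

\begin{lemma}\label{descent}
Let $\cX$ be a space and $\mu\in H^{2b+1,b}(\cX,\Z)$. Let $\cP$ be the homotopy fibre of $\mu:\cX\to K(\Z(b),2b+1)$. Then $\cP\to\cX$ is locally surjective, and for every abelian group $B$ the diagram
$$H^{2b,b}(\cX,B)\to H^{2b,b}(\cP,B)\rightrightarrows H^{2b,b}(\cP\times_{\cX}\cP,B)$$
is an equalizer. Fibres and fibre products are taken in the Nisnevich-local homotopy theory.
\end{lemma}

\begin{proof}
The complex $\Z(b)$ has no cohomology sheaves above degree $b$. So $K(\Z(b),2b+1)$ is locally connected, and $\cP\to\cX$ is a locally surjective principal fibration with fibre $K_b$. Its \v Cech nerve has terms $\cP\times K_b^p$ and gives a spectral sequence
$$E_1^{p,q}=H^{q,b}(\cP\times K_b^p,B)\Longrightarrow H^{p+q,b}(\cX,B).$$
By purity, $H^{q,b}(-,B)$ with supports of codimension at least $b$ vanishes for $q<2b$. This vanishing passes to homotopy colimits and retracts. Hence (O6) gives $\tH^{q,b}(\cZ_+\wedge K_b,B)=0$ for $q<2b$ and every space $\cZ$.

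So the rows with $q<2b$ come from constant cosimplicial groups, and $E_2^{p,q}=0$ for $p>0$, $q<2b$. The spectral sequence therefore converges, and $H^{2b,b}(\cX,B)=E_2^{0,2b}$.
\end{proof}

\section{A transgression theorem}\label{trans}

Put $\Lambda=\Z_{(l)}$. Let $H90(w)$ be the statement that $H^{w+1,w}_{et}(F,\Lambda)=0$ for all fields $F$ of characteristic zero. It is classical for $w=0,1$. \emph{In Sections \ref{trans}--\ref{h90} we assume $H90(w)$ for all $w<n$.}

This assumption has the following consequences, proved for every prime $l$ in \cite[\S\S5--6 and pp.~96--97]{V1}. Their proofs involve only extensions of the base field, so the restriction to characteristic zero is harmless. We write $\alpha$ for the morphism from the \'etale site to the Nisnevich site.

\begin{itemize}
\item[(R1)] For $w<n$ the norm residue homomorphism of weight $w$ is bijective, and $\Z/l(w)\cong\tau_{\le w}R\alpha_*\mu_l^{\otimes w}$.
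\item[(R2)] If $F$ is $l$-special and $E/F$ is cyclic of degree $l$ with character $\chi$, then
$H_{et}^{n-1}(E,\Z/l)\xrightarrow{N}H_{et}^{n-1}(F,\Z/l)\xrightarrow{\chi}H_{et}^n(F,\Z/l)$ is exact.
\item[(R3)] If $F$ is $l$-special and $K_n^M(F)/l=0$, then $H_{et}^{n+1,n}(F,\Lambda)=0$.
\item[(R4)] The cone $K(n)$ of $\Lambda(n)\to\tau_{\le n+1}R\alpha_*\alpha^*\Lambda(n)$ is an effective motivic complex, and $\Hom(A(1),K(n)[*])=0$ for all effective $A$. For smooth connected $Y$ one has $H^*(Y,K(n))=H^*(k(Y),K(n))$.
\end{itemize}

From now on $m=n-1$, $d=l^m-1$, $b=d/(l-1)$, and $X$ is a $\nu_m$-variety given by Theorem \ref{nu}. The aim of the section is to find, over each splitting field, a cycle of codimension $b$ on $X$ whose $(l-1)$-st power has degree prime to $l$.

Let $\cX$ be the \v Cech simplicial scheme of the disjoint union of all splitting varieties, one from each isomorphism class. Let $\tX$ be the cone of $\cX_+\to S^0$. For a splitting variety $Y$ the projection $\cX\times Y\to Y$ is an equivalence, so $\tX\wedge Y_+$ is contractible. The map $\cX\to\Spec k$ is an \'etale-local equivalence. Also, for any coefficients,
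\begin{equation}\label{shift}
H^{p,q}(\cX)\cong\tH^{p+1,q}(\tX)\qquad(p>q).
\end{equation}

\begin{lemma}\label{margolis}
On $\tH^{*,*}(\tX)$ one has $\ker Q_i=\operatorname{im}Q_i$ for $0\le i\le m$, and reduction identifies $\tH^{*,*}(\tX,\Lambda)$ with $\ker Q_0$. Moreover $\tH^{p,q}(\tX)=0$ if $q<n$ and $p\le q+1$.
\end{lemma}

\begin{proof}
The splitting variety $\Spec k(\sqrt[l]{a_1})$ has degree $l$. By transfer, $l$ kills $\tH^{*,*}(\tX,\Lambda)$. This gives both assertions about $Q_0$.

For $i>0$ apply Lemma \ref{slant} to $\cZ=\tX$ and a splitting $\nu_i$-variety. The map $j$ is then bijective. So if $Q_ix=0$, then $x$ is a unit multiple of $Q_i\int j^{-1}x$.

In the range of the last assertion, (R1) embeds $\tH^{p,q}(\tX)$ in the \'etale cohomology of $\tX$, which is zero.
\end{proof}

\begin{lemma}\label{mono}
The operation $Q_m\cdots Q_0$ is injective on $H^{n,n-1}(\cX)$. The group $H^{n+1,n}(\cX,\Lambda)$ embeds in $H^{2lb+2,lb+1}(\cX,\Lambda)$.
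\end{lemma}

\begin{proof}
Let $\epsilon\in\{0,1\}$ and $0\ne x\in\tH^{n+1+\epsilon,n-1+\epsilon}(\tX)$. Suppose that $Q_i\cdots Q_\epsilon x=0$, with $i\le m$ minimal. Then $Q_{i-1}\cdots Q_\epsilon x=Q_iz$ for some $z\ne0$. The bidegree $(p,q)$ of $z$ satisfies
$$p-q=2+\sum_{\epsilon\le s<i}l^s-l^i\le1,\qquad q=n-1+\epsilon+\sum_{\epsilon\le s<i}(l^s-1)-(l^i-1)<n .$$
This contradicts Lemma \ref{margolis}.

By (\ref{shift}), the case $\epsilon=0$ is the first assertion. For $\epsilon=1$ the target of $Q_m\cdots Q_1$ is $\tH^{2lb+3,lb+1}(\tX)$. This operation preserves $\ker Q_0$, which gives the second assertion.
\end{proof}

\begin{lemma}\label{delta}
There is a non-zero class $\delta\in H^{n,n-1}(\cX)$.
\end{lemma}

\begin{proof}
Identify $\mu_l$ with $\Z/l$. The image $a'$ of $a$ in $H^n_{et}(k,\Z/l)$ is non-zero. Otherwise (R2) and (R1) would give $\{a_1,\dots,a_{n-1}\}=N(z)$ with $z\in K^M_{n-1}(k(\sqrt[l]{a_n}))/l$, and then $a=N(z\cdot\{a_n\})=0$.

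By (R1) there is an exact sequence
$$H^{n,n-1}(\cX)\to H^n_{et}(\cX,\Z/l)\to H^0(\cX,R^n\alpha_*\Z/l).$$
The middle group is $H^n_{et}(k,\Z/l)$. Sections of $R^n\alpha_*\Z/l$ over smooth schemes are detected at generic points, so $a'$ maps to zero. Let $\delta$ be a preimage of $a'$.
\end{proof}

Let $\mu\in H^{2b+1,b}(\cX,\Z)$ be the integral Bockstein of $Q_1\cdots Q_{m-1}\delta$. Its reduction is killed by $Q_0,\dots,Q_{m-1}$. By Lemmas \ref{relation} and \ref{mono},
\begin{equation}\label{gamma}
\gamma:=\beta P^b\mu=\pm Q_m\mu\ne0,\qquad Q_m\gamma=0 .
\end{equation}
Since $H^{2b+1,b}(\cX\times X,\Z)=H^{2b+1,b}(X,\Z)=0$, the sequence (\ref{les}) lets us choose
$$\mu'\in\tH^{2b+1,b}(\cX_+\wedge\hX,\Z)\quad\text{with}\quad j(\mu')=\mu .$$
A finitely generated splitting field $F$ is the function field of a splitting variety, so $\Spec F$ maps to $\cX$. By (\ref{les}) there is a unique $h_F\in CH^b(X_F)$ with $\partial h_F=\mu'_F$.

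\begin{theorem}\label{degree}
The integer $c=\deg h_F^{l-1}$ is independent of $F$ and prime to $l$.
\end{theorem}

\begin{proof}
Consider the class
$$\textstyle\theta=\int P^b\mu'\in H^{2b,b}(\cX).$$
We show that $\beta\theta\ne0$, and that $\beta\theta$ would vanish if $l$ divided $c$.

Put $\gamma'=\beta P^b\mu'$, so that $j(\gamma')=\gamma$. By (\ref{gamma}) we have $j(Q_m\gamma')=0$. Hence $Q_m\gamma'$ is the boundary of a class in $H^{2(lb+d)+2,\,lb+d}(X)$, and this group is zero. Lemma \ref{slant} now gives
$$\textstyle Q_m\beta\theta=\pm Q_m\int\gamma'=\pm\frac{s_d(X)}l\,\gamma\ne0 .$$

Let $\cP$ be the homotopy fibre of $\mu$. Since $\mu$ vanishes on $\cP$, there is $h\in H^{2b,b}(\cP\times X,\Z)$ with $\partial h=\mu'|_{\cP}$. By (O2) we have $P^b\mu'|_{\cP}=\partial(h^l)$, and therefore
\begin{equation}\label{theta}
\theta|_{\cP}=\pm\pi_*(h^l)\bmod l .
\end{equation}
The two pull-backs $h_0,h_1$ of $h$ to $(\cP\times_{\cX}\cP)\times X$ have the same boundary. So $h_1=h_0+u$ for some $u\in H^{2b,b}(\cP\times_{\cX}\cP,\Z)$. For $i<l-1$ the class $\pi_*(h_0^i)$ has negative weight and vanishes. The binomial theorem and the projection formula give
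\begin{equation}\label{binom}
\pi_*(h_1^{l-1})=\pi_*(h_0^{l-1}),\qquad \pi_*(h_1^l)=\pi_*(h_0^l)+l\,u\,\pi_*(h_0^{l-1}).
\end{equation}
By the first equation, $\pi_*(h^{l-1})$ descends to an element of $H^{0,0}(\cX,\Z)=\Z$. Each $\Spec F\to\cX$ lifts to $\cP$, and $h$ pulls back to $h_F$. So this element is $c$, for every $F$.

Suppose that $l\mid c$. By the second equation of (\ref{binom}) and Lemma \ref{descent}, the class $\pi_*(h^l)\bmod l^2$ descends to $H^{2b,b}(\cX,\Z/l^2)$. The reduction of the descended class is $\pm\theta$, by (\ref{theta}) and the injectivity in Lemma \ref{descent}. Hence $\beta\theta=0$, a contradiction.
\end{proof}

\begin{cor}\label{generic}
An $l$-special extension $F$ of $k$ splits $a$ if and only if $X(F)\ne\emptyset$.
\end{cor}

\begin{proof}
A splitting field contains a finitely generated one, over which $X$ has a zero-cycle of degree $c$. The converse holds because $X$ is a splitting variety.
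\end{proof}

\section{The Rost motive}\label{motive}

In this section we split a motive off $M(X)$ and draw two consequences. We work in the stable category $DM(k,\Lambda)$, which contains the effective motives as a full subcategory. Write $\{i\}$ for $(i)[2i]$ and $\one$ for $M(\cX)$.

Let $DM_{\cX}$ be the localizing subcategory generated by the motives $M(Y\times U)(q)$, with $Y$ a splitting variety, $U$ smooth and $q\in\Z$. It contains $\one$. The cone of $\one\to\Lambda$ is killed by tensoring with $M(Y)$, or with its dual $M(Y)\{-\dim Y\}$. Hence $DM_{\cX}$ is a tensor category with unit $\one$, in which $M(X)$ has dual $M(X)\{-d\}$. For the same reason,
\begin{gather}
\Hom(A,A'\otimes\one)=\Hom(A,A')\quad\text{for }A\in DM_{\cX},\label{h1}\\
\Hom(\Lambda,M(X)(q)[p])=\Hom(\one,M(X)(q)[p]).\label{h2}
\end{gather}
An object of $DM_{\cX}$ which vanishes over all finitely generated splitting fields is zero. Indeed, by the coniveau spectral sequence it receives no non-zero map from any shift of a generator.

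By (\ref{h1}) we can define $M$ by a triangle
$$\one\{b\}\to M\to\one\xrightarrow{\mu}\one\{b\}[1].$$
Put $R=\Sym^{l-1}M$ and $R_0=\Sym^{l-2}M$. In the underlying monoidal $\infty$-category, $M$ is a filtered object with graded pieces $\one$ and $\one\{b\}$. For $i<l$ the functor $\Sym^i$ is a summand of the tensor power, so it commutes with passage to the associated graded object. Thus $\Sym^iM$ has graded pieces $\one\{sb\}$ for $0\le s\le i$, which we label by the monomials $e_0^{i-s}e_1^s$.

On these pieces, multiplication by $\one\{b\}\to M$ induces multiplication by $e_1$, and contraction with $M\to\one$ induces $\partial/\partial e_0$. Since $1,\dots,l-1$ are invertible, we obtain triangles
\begin{gather}
R_0\{b\}\to R\to\one\to R_0\{b\}[1],\label{t1}\\
\one\{d\}\to R\to R_0\to\one\{d\}[1].\label{t2}
\end{gather}

The class $\mu'$ is a map from the cone of $M(X)\to\one$ to $\one\{b\}[1]$ which extends $\mu$. Completing it to a map of triangles gives $\lambda_1:M(X)\to M$ over $\one$. The diagonal of $X$ and $\lambda_1^{\otimes(l-1)}$ define $\lambda:M(X)\to R$, again over $\one$. Let $\lambda^\vee:R^\vee\{d\}\to M(X)$ be its dual in $DM_{\cX}$.

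\begin{proposition}\label{split}
The map $\lambda\lambda^\vee$ is an isomorphism. In particular $\lambda$ is a split epimorphism and $\lambda^\vee$ is a split monomorphism.
\end{proposition}

\begin{proof}
We may check this over a finitely generated splitting field $F$. There $\one=\Lambda$, $M=\Lambda\oplus\Lambda\{b\}$ and $\lambda_1=(1,\pm h_F)$. The components of $\lambda$ are unit multiples of $h_F^i$ for $0\le i<l$. So the matrix entries of $\lambda\lambda^\vee$ are unit multiples of
$$\pi_*(h_F^{i+j})\in CH^{(i+j)b-d}(\Spec F)\otimes\Lambda .$$
This class is $c$ if $i+j=l-1$ and zero otherwise. Apply Theorem \ref{degree}.
\end{proof}

\begin{cor}\label{inj}
The restriction $H^*(\cX,K(n))\to H^*(k(X),K(n))$ is injective.
\end{cor}

\begin{proof}
By (R4) and (\ref{t1}), the source is $\Hom(R,K(n)[*])$. The map $\lambda$ embeds this group in $H^*(X,K(n))$, which is the target by (R4).
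\end{proof}

\begin{cor}\label{vanish}
Suppose that the map
\begin{equation}\label{normmap}
\Hom(\Lambda,\one(1)[1])\to\Hom(\Lambda,\Lambda(1)[1])=k^*\otimes\Lambda
\end{equation}
is injective. Then $H^{2lb+2,lb+1}(\cX,\Lambda)=0$.
\end{cor}

\begin{proof}
We use coefficients in $\Lambda$. The group $H^{2lb+2,lb+1}(R)$ is a summand of $CH^{lb+1}(X)\otimes\Lambda=0$. So by (\ref{t1}) the group in question is a quotient of $H^{2d+1,d+1}(R_0)$. By (\ref{t2}) and $H^{0,1}(\cX)=0$, the latter is the kernel of $H^{2d+1,d+1}(R)\to H^{1,1}(\cX)$. By (\ref{h1}) and duality this map is
$$\rho_*:\Hom(\one,R^\vee\{d\}(1)[1])\to\Hom(\one,\one(1)[1]),$$
where $\rho:R^\vee\{d\}\to\one$ is dual to the first arrow of (\ref{t2}).

Let $\rho x=0$. By Proposition \ref{split} and (\ref{h2}), $x$ extends to $x':\Lambda\to R^\vee\{d\}(1)[1]$. The image of $\rho x'$ under (\ref{normmap}) vanishes in $H^{1,1}(\cX)$. The group $k^*\otimes\Lambda$ injects into $H^{1,1}(\cX)$, as one sees by restricting to $X$. So $\rho x'=0$ by hypothesis.

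The fibre of $\rho$ is an iterated extension of the motives $\one\{sb\}$ with $1\le s<l$. For these $s$ we have $\Hom(\Lambda,\one(sb+1)[2sb+1])=0$, because the complex $\one(q)[q]$ lies in degrees $\le0$. Hence $x'=0$.
\end{proof}

\section{Hilbert 90 for symbols}\label{h90}

Following \cite[\S4]{R1}, let $G(k)$ be the abelian group with generators $[E,u]$, where $E/k$ is a finite splitting field and $u\in E^*$. The relations are:
\begin{enumerate}
\item $[E,uu']=[E,u]+[E,u']$;
\item $[E',u]=[E,N_{E'/E}u]$ for every $k$-embedding $E\to E'$ of finite splitting fields;
\item $\sum_{p\in C}[k(p),\partial_p\{f,g\}]=0$ for every splitting variety $C$ of dimension one and all $f,g\in k(C)^*$, where $\partial_p$ is the tame symbol.
\end{enumerate}
By Weil reciprocity the norms define a homomorphism $N:G(k)\to k^*$. This section proves the following theorem of Rost.

\begin{theorem}\label{hilbert}
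The map $N:G(k)\to k^*$ is injective.
\end{theorem}

Call a smooth variety $U$ \emph{$k$-complete} if it is dense and open in a projective variety $\overline U$ with $\overline U(k)=U(k)$. Closed points of the boundary then have degree divisible by $l$, so $\deg:CH_0(U)\to\Z/l$ is well defined. Products of $k$-complete varieties are $k$-complete, and so are smooth varieties projective over them.

\begin{lemma}\label{compare}
Let $U,V$ be connected $k$-complete varieties, and let $\xi,\eta$ be torsors on them under a finite \'etale $k$-group $\Gamma$. Fix a representation of $\Gamma$ and a polynomial $\kappa$ in the Chern classes of the associated bundle, homogeneous of degree $\dim V$. Suppose that:
\begin{itemize}
\item[(a)] $\deg(\kappa(\xi)z)\ne0$ in $\Z/l$ for some $z\in CH_{\dim V}(U)$;
\item[(b)] for $F=k(U)^{(l)}$, the torsor $\xi_F$ is isomorphic to the fibre of $\eta$ at some point of $V(F)$.
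\end{itemize}
Then $\deg\kappa(\eta)\ne0$, and every fibre of $\eta$ over $V(k)$ is isomorphic to a fibre of $\xi$ over $U(k)$.
\end{lemma}

\begin{proof}
The point and the isomorphism in (b) are defined over a finite extension of $k(U)$ of degree prime to $l$. Choose a smooth projective model $W$ of this extension with morphisms $f:W\to\overline U$ and $g:W\to\overline V$. The open set $W_0=f^{-1}U\cap g^{-1}V$ contains $W(k)$. Since $W_0$ is normal, the generic isomorphism $f^*\xi\cong g^*\eta$ extends over it.

By the projection formula, $f^*(\kappa(\xi)z)$ has non-zero degree on $f^{-1}U$, and hence on $W_0$. Extend $f^*z|_{W_0}$ to a cycle $z'$ on $g^{-1}V$, and write $g_*z'=e[V]$. Then
$$e\deg\kappa(\eta)=\deg(g^*\kappa(\eta)\cdot z')\ne0\quad\text{in }\Z/l .$$
For $v\in V(k)$, the refined pull-back of $z'$ to $v$ is a zero-cycle of degree $e$ on $g^{-1}(v)$. So this fibre has a rational point $w$. It lies in $W_0$, and $\xi_{f(w)}\cong\eta_v$.
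\end{proof}

Let $\mu_l\cong\Z/l$ act on $X^l$ by cyclic permutations, and put
$$S=(X^l-\text{diagonal})/\mu_l .$$
This variety is smooth and geometrically connected of dimension $l^n-l$. Its boundary in $X^l/\mu_l$ is $X$, so it is $F$-complete for every $l$-special $F\supset k$ with $a_F\ne0$.

Let $\eta$ be the tautological $\mu_l$-torsor on $S$, and $w$ the first Chern class of the associated line bundle. For $F$ as above, \emph{the fibres of $\eta$ over $S(F)$ are exactly the torsors $\Spec E$ in which $E/F$ is a splitting field of degree $l$}. Indeed, a fibre maps to $X$, so it has this form. Conversely, Corollary \ref{generic} gives a point of $X(E)$. It is not defined over $F$, and its conjugates define the required point of $S(F)$.

\begin{proposition}[Chain lemma]\label{chain}
One has $\deg w^{l^n-l}\ne0$ on $S$. Any two splitting fields $E_0,E_1$ of degree $l$ over $k$ embed in a central division algebra $A$ of degree $l$, all of whose splitting fields split $a$.
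\end{proposition}

\begin{proof}
Let $U$ be the open subset of the tower of Lemma \ref{tower} where no $f_i$ vanishes. It is $k$-complete by Lemma \ref{points}. Let $\xi$ be the torsor of $f_1$. We apply Lemma \ref{compare} with $V=S$ and $\kappa=c_1^{l^n-l}$.

Condition (a) follows from Lemma \ref{tower} and the perfect pairing on the tower. Since $U$ has a rational point, $a$ is non-zero over $F=k(U)^{(l)}$. By Lemma \ref{points}, $F(\sqrt[l]{f_1})$ is then a splitting field of degree $l$, which gives (b).

We obtain the first assertion. We also find that every splitting field of degree $l$ is $k(\sqrt[l]{f_1(t)})$ for some $t\in U(k)$. Moves of the first kind do not change the first entry, and moves of the second kind preserve the symbol of the first two entries. So there are $a'_2,\dots,a'_n\in k^*$ such that, modulo $l$,
$$a=\{a_1,a'_2,\dots,a'_n\},\qquad\{a_1,a'_2\}=\{f_1(t),f_2(t)\}.$$

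This holds for every presentation of $a$ as a symbol. Applying it to $E_0$, we may assume that $E_0=k(\sqrt[l]{a_1})$. Applying it again to $E_1$, we get a factor $\{a_1,a_2'\}$ of $a$ which is split by both fields. Let $A$ be the cyclic algebra $(a_1,a_2')$. A field splits $A$ if and only if $a_2'$ is a norm from its Kummer algebra for $a_1$, and hence if and only if it splits $\{a_1,a_2'\}$ \cite[\S4.7]{GS}. Thus $A$ is a division algebra, and $E_0,E_1$ embed in it as maximal subfields.
\end{proof}

Let $G_1(k)$ be the set of elements $[E,u]$ with $[E:k]=l$, and put $\cN(k)=N(G_1(k))$. The next proof recovers a special case of \cite{MS}.

\begin{proposition}[Multiplication principle]\label{mult}
The set $G_1(k)$ is a subgroup of $G(k)$, and $N$ is injective on it. In particular $\cN(k)$ is a group.
\end{proposition}

\begin{proof}
Let $[E:k]=l$. By the classical Hilbert 90, and relation 2 for the automorphisms of $E$, we have $[E,u]=0$ whenever $N(u)=1$. So it remains to show that $[E_0,x]+[E_1,y]\in G_1(k)$ for $E_0,E_1$ of degree $l$.

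After multiplying by elements of norm one, we may assume $x,y\notin k$. Embed both fields in the algebra $A$ of Proposition \ref{chain}. If $k(x)=k(y)$ there is nothing to prove. Otherwise $1,y,xy$ are linearly independent over $k$. Consider the plane curve
$$\operatorname{Nrd}(t_0+t_1y-t_2xy)=0 .$$
On each coordinate line its equation restricts to an irreducible form of degree $l$. So the curve is integral, and it meets each of these lines transversally in one closed point. Over its function field $A$ has a non-zero element of reduced norm zero, so $A$ splits there. Hence the normalization of the curve is a splitting variety.

The points on $t_0=0$, $t_1=0$ and $t_2=0$ have residue fields $k(x)$, $k(xy)$ and $k(y)$. At these points $t_1/t_2=x$, $t_0/t_2=xy$ and $-t_0/t_1=y$ respectively. Relation 3 for $\{t_0/t_2,t_1/t_2\}$ therefore reads
$$[k(x),x]-[k(xy),xy]+[k(y),y]=0 .\qedhere$$
\end{proof}

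Everything so far holds for every $l$-special base field over which $a\ne0$. We now use it over extensions of $k$.

\begin{proposition}[Norm principle]\label{np}
Let $L/k$ have degree $l$, and suppose $a_L\ne0$. Every element of $\cN(L)$ is a product of norms $N_{E_iL/L}(u_i)$, where the $E_i/k$ are splitting fields of degree $l$.
\end{proposition}

\begin{proof}
Put $r=l^n$. We apply Lemma \ref{compare} to $\Gamma=R_{L/k}\mu_l$ with its representation $R_{L/k}\mathbf A^1$, and to $\kappa=c_l^{\,r-1}$. The $\Gamma$-torsors over a field $F$ are classified by $(F\otimes L)^*$ modulo $l$-th powers.

\emph{The variety $V$.} Let $\cE$ be the sheaf of algebras of rank $l$ on $S$ whose spectrum is $\eta$. Let $P=\PP(\cE)$ be its bundle of lines, of dimension $r-1$. The norm is a form on $\cO_P(-1)$. It defines a $\mu_l$-torsor on the open set $P^\circ$ where it is non-zero.

Let $F$ be $l$-special with $a_F\ne0$. The fibres of $\cE$ over $S(F)$ are the splitting fields of degree $l$. So $P^\circ(F)=P(F)$, and the fibres of our torsor over $P^\circ(F)$ are exactly the classes of the elements of $\cN(F)$. Put $V=R_{L/k}(P_L^\circ)$, with the Weil restriction of this torsor. It is connected and $k$-complete, of dimension $l(r-1)$.

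\emph{The variety $U$.} Write $L=k(\varepsilon)$, and let $\varepsilon=\varepsilon_1,\dots,\varepsilon_l$ be the conjugates of $\varepsilon$. Let $Z$ be the blow-up of $\PP(\cO\oplus\cE)$ along $S\times\Spec L$, embedded by $(1:\varepsilon)$. It has dimension $r$.

Over $L$ the centre consists of the $l$ disjoint sections $(1:\varepsilon_j)$. Let $B_1,\dots,B_l$ be the exceptional divisors, and let $H$ be the pull-back of $c_1(\cO(1))$. Since $\cO(1)$ is trivial on the sections,
\begin{equation}\label{blow}
HB_j=0,\qquad B_jB_{j'}=0\quad(j\ne j').
\end{equation}
The linear projection $(t:x)\mapsto x-\varepsilon_jt$ is a morphism $Z_L\to P_L$, and it pulls $c_1(\cO(1))$ back to $H-B_j$. These $l$ morphisms are conjugate, so they define a $k$-morphism $Z\to R_{L/k}(P_L)$.

Let $Z^\circ$ be the preimage of $V$. It contains all $L$-points of $Z$, so it is both $k$-complete and $L$-complete. Put $U=(Z^\circ)^l$. Let $\xi$ be the product of the $l$ torsors pulled back from $V$ through the factors.

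\emph{Condition (b).} The variety $S$ has a rational point, and hence so does $U$. Thus $a$ is non-zero over $L(U)$. For $F=k(U)^{(l)}$, it remains non-zero over the $l$-special field $F\otimes L$. The class of $\xi_F$ is a product of $l$ elements of $\cN(F\otimes L)$. It lies in $\cN(F\otimes L)$ by Proposition \ref{mult}, so it is the class of a fibre over $V(F)=P^\circ(F\otimes L)$.

\emph{Condition (a).} Modulo $l$ we have $c(\cE)=\prod_{s\in\F_l}(1+sw)=1-w^{l-1}$. Since $l-1$ divides $r-l$, the Segre class of $\cE$ of degree $r-l$ is $w^{r-l}$. So by Proposition \ref{chain},
$$\deg_{Z^\circ}H^r=\deg_Sw^{r-l}\ne0 .$$
Use a first index $i$ for classes from the $i$-th factor of $U$, and take $z=H_1^l$. This cycle is defined over $k$. The degree of $\kappa(\xi)z$ may be computed over $L$, where
$$\kappa(\xi)z=\pm H_1^l\prod_{j=1}^l\Bigl(\sum_{i=1}^l(H_i-B_{ij})\Bigr)^{r-1}.$$
A monomial contributes only if it has degree $r$ on each factor. By (\ref{blow}), its part on the $i$-th factor must be $H_i^r$ or some $B_{ij}^r$. The latter is impossible, because $B_{ij}$ occurs with exponent at most $r-1$. We may therefore drop all the $B_{ij}$, and
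$$\deg(\kappa(\xi)z)=\pm\frac{(lr-l)!}{(r-l)!\,(r!)^{l-1}}\,(\deg H^r)^l .$$
The coefficient is $\prod_{i=1}^{l-1}\binom{ir+r-l}{r}$. By Lucas' theorem it is congruent to $(l-1)!$ modulo $l$. This proves (a).

Lemma \ref{compare} now shows that every element of $\cN(L)$ is, up to an $l$-th power, the class of $\xi$ at a point of $U(k)$. That point lies over $l$ points of $S(k)$, with fibres $E_1,\dots,E_l$. The class is then a product of norms from the fields $E_i\otimes L=E_iL$. An $l$-th power in $L^*$ is also such a norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hilbert}]
By Proposition \ref{mult} it suffices to show that every generator $[E,u]$ lies in $G_1(k)$. We use induction on $[E:k]$, for all base fields at once. Suppose $[E:k]>l$, and choose $L\subset E$ of degree $l$ over $k$. If $L$ splits $a$, apply relation 2.

Otherwise $[E,u]\in G_1(L)$ by induction. Proposition \ref{np} and the injectivity of $N$ on $G_1(L)$ give $[E,u]=\sum[E_iL,u_i]$ in $G(L)$. The relations of $G(L)$ also hold in $G(k)$. So in $G(k)$ we have
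$$[E,u]=\sum[E_i,N_{E_iL/E_i}u_i]\in G_1(k).\qedhere$$
\end{proof}

\section{The Bloch--Kato conjecture}\label{final}

We can now prove the main result.

\begin{theorem}\label{main}
Let $l$ be a prime and $F$ a field of characteristic different from $l$. For every $n\ge0$ the norm residue homomorphism $K_n^M(F)/l\to H^n_{et}(F,\mu_l^{\otimes n})$ is bijective.
\end{theorem}

\begin{proposition}\label{step}
Assume $H90(w)$ for $w<n$, and let $k$, $a$ and $X$ be as in Section \ref{trans}. Then $H^{n+1,n}_{et}(k,\Lambda)\to H^{n+1,n}_{et}(k(X),\Lambda)$ is injective.
\end{proposition}

\begin{proof}
For smooth projective $Y$, duality and the Gersten resolution identify $\Hom(\Z,M(Y)(1)[1])$ with the quotient of $\bigoplus_{y\text{ closed}}k(y)^*$ by the tame symbols of curves, functorially in $Y$ (see \cite[\S1]{SJ}). The complexes $M(Y)(1)[1]$ lie in degrees $\le0$. So $\Hom(\Lambda,\one(1)[1])$ is generated over $\Lambda$ by the images of these groups, for $Y$ a splitting variety.

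Any two maps from a scheme to $\cX$ are homotopic. Hence the relations of $G(k)$ hold among these generators, and we get a surjection $G(k)\otimes\Lambda\to\Hom(\Lambda,\one(1)[1])$. Its composite with (\ref{normmap}) is $N\otimes\Lambda$. By Theorem \ref{hilbert}, the map (\ref{normmap}) is injective. Corollary \ref{vanish} and Lemma \ref{mono} then give $H^{n+1,n}(\cX,\Lambda)=0$.

By the definition of $K(n)$, the group $H^{n+1,n}_{et}(k,\Lambda)=H^{n+1,n}_{et}(\cX,\Lambda)$ therefore injects into $H^{n+1}(\cX,K(n))$. By Corollary \ref{inj} it injects into $H^{n+1}(k(X),K(n))$. This last map factors through $H_{et}^{n+1,n}(k(X),\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove $H90(n)$ by induction on $n\ge2$. The functor $H^{n+1,n}_{et}(-,\Lambda)$ commutes with filtered unions of fields. By transfer, it is injective for extensions of degree prime to $l$.

Let $F$ have characteristic zero, and let $a$ be a symbol of length $n$ over $F$. Pass to $F^{(l)}$ and, if $a$ is non-zero there, to the function field of $X$. This kills $a$. By Proposition \ref{step}, it is injective on $H^{n+1,n}_{et}(-,\Lambda)$.

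By transfinite induction we find an $l$-special extension of $F$ which kills all symbols of $F$ and is still injective on this group. Repeat the construction countably many times and take the union $F_\infty$. It is $l$-special and $K_n^M(F_\infty)/l=0$. So $H^{n+1,n}_{et}(F_\infty,\Lambda)=0$ by (R3), and the same holds for $F$. This proves $H90(n)$ for all $n$, and (R1) gives the theorem in characteristic zero.

If $F$ has characteristic $p>0$ with $p\ne l$, choose a complete discretely valued field $F'$ of characteristic zero with residue field $F$. A uniformizer gives decompositions
\begin{align*}
K_n^M(F')/l&\cong K_n^M(F)/l\oplus K_{n-1}^M(F)/l,\\
H_{et}^n(F',\mu_l^{\otimes n})&\cong H_{et}^n(F,\mu_l^{\otimes n})\oplus H_{et}^{n-1}(F,\mu_l^{\otimes(n-1)}),
\end{align*}
compatible with the norm residue homomorphisms \cite[Chapters 6--7]{GS}. So the theorem for $F$ follows from the theorem for $F'$.
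\end{proof}

Theorem \ref{main} implies the comparison of motivic cohomology with its \'etale version. This implication is proved in \cite{SV,GL1} and \cite[\S6]{V1}, with \cite{GL2} supplying the part at the characteristic, and we do not change it.

\begin{cor}
Let $\cZ$ be a pointed smooth simplicial scheme over any field. Consider the map $\tH^{p,q}(\cZ,B)\to\tH^{p,q}_{et}(\cZ,B)$. For finite cyclic $B$ it is bijective when $p\le q$ and injective when $p=q+1$. For $B=\Z$ it is bijective when $p\le q+1$ and injective when $p=q+2$.
\end{cor}

\end{document}
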